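\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\quad\ignorespaces}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\fm}{\mathfrak m}\newcommand{\fS}{\mathfrak S}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cN}{\mathcal N}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\out}{\mathrm{out}}\newcommand{\inn}{\mathrm{in}}
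\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SH}{SH}\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{Quillen's local parameter conjecture\\[3pt]
in residue characteristic at least the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a regular local ring of mixed characteristic $(0,p)$ and dimension $d$, with a regular parameter $r$. We show that finitely generated projective $R[1/r]$-modules are free whenever $p\ge d$, however large the dimension or the ramification. We also answer a question of Suslin: if $(n-1)!$ is invertible in a local ring $C$, then unimodular rows of length $n$ over polynomial rings over $C$ are completable. This gives the Bass--Quillen conjecture for $p>d$. Both results come from a theorem which descends divisibility of unimodular rows along families of acyclic curves. For Quillen's conjecture, a tower of such curves lets us tilt a row to characteristic $p$, where an explicit homotopy contracts it.
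\end{abstract}

\tableofcontents

\part{The main results}

\section{Introduction}

Quillen asked whether all finitely generated projective modules over $R[1/r]$ are free, for a regular local ring $R$ and a regular parameter $r$ \cite{Qui}. Write $Q_d$ for this assertion in dimension $d$. It holds for rings containing a field, by Bhatwadekar--Rao \cite{BR} and Popescu's desingularization theorem. Gabber proved it for $d\le3$; see \cite{Swa}. \v Cesnavi\v cius treated rings that are geometrically regular over a Dedekind subring containing $r$ \cite{Ces24}. Recently Li proved $Q_4$ for every residue characteristic, by integral calculations in algebraic and hermitian $K$-theory \cite{Li}. Here we prove $Q_d$ for all $d$, provided that the residue characteristic is at least $d$.

The Bass--Quillen conjecture predicts the same freeness over polynomial rings over $R$. It is a theorem of Lindel and Popescu for unramified $R$; see \cite[\S2.1]{Ces22}. In dimension three it is due to Rao when $6$ is invertible \cite{Rao}, and to Li in general. Suslin proposed to approach it through a question about arbitrary local rings $C$: if $(n-1)!\in C^\times$, is every unimodular row of length $n$ over $C[t]$ completable \cite{Sus}? Special cases were obtained by Roitman and Rao \cite{Roi,Rao}. We answer this question in general.

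All rings are commutative and all projective modules are finitely generated. A \emph{regular parameter} of $(R,\fm)$ is an element of $\fm\setminus\fm^2$.

\begin{theorem}[The local Quillen theorem for $p\ge d$]\label{main}
Let $R$ be a regular local ring of mixed characteristic $(0,p)$ and dimension $d\le p$. Let $r$ be a regular parameter and $A=R[1/r]$. Then all projective $A$-modules are free. Moreover, for each $g\ge1$, the group $\Sp_{2g}(A)$ acts transitively on unimodular columns of length $2g$.
\end{theorem}

\begin{theorem}[Suslin's question]\label{suslin}
Let $C$ be a local ring in which $(n-1)!$ is invertible. Every unimodular row of length $n$ over $C[t_1,\dots,t_s]$ is the first row of an invertible matrix. Consequently, if $R$ is regular local of dimension $d$ and $d!\in R^\times$, then all projective $R[t_1,\dots,t_s]$-modules are free.
\end{theorem}

We do not prove the full conjecture. After Theorem~\ref{main} and the results above, what remains is the range $d\ge5$, $p<d$, so finitely many primes in each dimension. Our proof is independent of \cite{Li}, and does not recover its cases $p=2,3$.

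\subsection{Two divisibility theorems}

From now on $p$ is an odd prime, $n\ge3$, and $m$ is an even positive integer prime to $p$. Rings are $\Z_{(p)}$-algebras. Put
\[
 \psi(a_1,\dots,a_n)=(a_1^m,a_2,\dots,a_n).
\]

\begin{definition}
A row $v\in\Um_n(C)$ is \emph{divisible} if its orbit under the elementary group $E_n(C)$ meets $\psi(\Um_n(C))$.
\end{definition}

Equivalently, the orbit contains a row whose first entry is an $m$th power modulo the other entries. A row with a unit entry is divisible. Suslin's theorem \cite{Sus}, \cite[Chapter~III, \S4]{Lam} states that
\begin{equation}\label{factorial}
 \text{divisible rows are completable if $(n-1)!$ divides $m$.}
\end{equation}
Recall that $v$ is completable if and only if $P_v=C^n/Cv$ is free.

We prove two results about this notion, neither of which has a hypothesis on the dimension. Theorem~\ref{descent} says that divisibility descends along certain families of acyclic curves, which we call discs. Theorem~\ref{outer} says that rows over $R[1/r]$ become divisible on the region $|r|\ge|p|^e$, for every $e$.

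\subsection{Outline of the proof}

\paragraph{Descent of divisibility.}
The model for a disc is the curve $y^p=x+pz$. It is an affine line where $p$ is invertible, and modulo $p$ it adjoins a $p$th root of $x$. Part~II shows that the obstructions to divisibility are unchanged by passage to a disc. This is a rigidity statement of the kind introduced by Suslin and Gabber. Over the prime fields we reduce it to stable homotopy theory with a tower of Asok--Bachmann--Hopkins \cite{ABH}, as is done for other statements in \cite{Mat}. We then glue the two characteristics. The case of the affine line gives Theorem~\ref{suslin}.

\paragraph{Tilting.}
An infinite tower of discs makes Frobenius surjective modulo $p$. The approximation method of Kedlaya and Scholze \cite{Ked,Scho} then replaces a row by a row of Teichm\"uller representatives. Regularity allows us to treat $r$ as an independent variable $T$ in characteristic $p$, and the substitution $T\mapsto T/t$ contracts the row. Tilting has been applied before to purity \cite{CS} and to rigid motives \cite{Vez}. Discs take the place of the usual towers of $p$-power roots because unimodular rows have no transfers in general.

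\paragraph{The parameter divisor and freeness.}
The approximation says nothing on the tube $|r|\le|p|^e$. For large $e$, this tube is isomorphic to the one for the split ring $(R/r)[[r]]$, where the same contraction applies. We obtain families over a Tate algebra which join $P_v$ to a free module. Part~IV proves that such families are free when $p\ge d$.

\begin{center}
\begin{tabularx}{\textwidth}{@{}XXl@{}}
\toprule
Result & Main inputs & Location\\
\midrule
Discs are acyclic & Norm residue theorem, real spectra & Proposition~\ref{discacyclic}\\
Divisibility descends & Refined Postnikov tower, excision & Theorem~\ref{descent}\\
Divisibility outside the tube & Tilting, contraction & Theorem~\ref{outer}\\
Deformation to a free module & Splitting of the tube, contraction & Theorem~\ref{cross}\\
\bottomrule
\end{tabularx}
\end{center}

\subsection{Notation and conventions}

The letter $\ell$ denotes a prime divisor of $m$. A ring is \emph{admissible} if it is Noetherian and ind-\'etale over a finitely generated $\Z_{(p)}$-algebra. This class is stable under localization, henselization and extensions of finite type. For $k=\Z_{(p)}$, $\Q$ or $\F_p$, we call a $k$-algebra \emph{essentially smooth} if it is Noetherian and ind-\'etale over a smooth $k$-algebra. Presheaves on smooth $k$-schemes are evaluated on such algebras by passing to the colimit.

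We say that $C$ is \emph{$I$-henselian} if $(C,I)$ is a henselian pair. When an element $r\in C$ is fixed, $C\la t\ra$ is the $r$-adic completion of $C[t]$.

\part{Descent of divisibility}

\section{Henselian pairs and discs}

\begin{lemma}[Lifting divisibility]\label{hensel}
If $C$ is $I$-henselian, a row $v\in\Um_n(C)$ is divisible if and only if it is divisible over $C/I$.
\end{lemma}
\begin{proof}
Suppose that $v$ is divisible over $C/I$. Elementary matrices lift, so we may assume that $v_1$ is an $m$th power modulo $I+(v_2,\dots,v_n)$. It is a unit of the $I$-henselian ring $C/(v_2,\dots,v_n)$, and $m$ is invertible. Hence it is an $m$th power in that ring.
\end{proof}

\begin{definition}\label{discdef}
A \emph{twisted line} over $C$ is one of the algebras
\[
 C[z],\qquad C[y,z]/(y^p-x-pz),\qquad C[y,z]/(y^p-x-pxz),
\]
where $x\in C$. In the third case we require $p\in\sqrt{xC}$. The \emph{centre} of a twisted line is its quotient by $z$, which is free of rank $1$ or $p$ over $C$.

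A \emph{predisc} over $C$ is an ind-\'etale algebra $C'$ over a twisted line, together with a homomorphism to the centre over that line. It is a \emph{disc} if, for every $\ell$, its geometric fibres over $C$ have the \'etale $\Z/\ell$-cohomology of a point. We call such fibres \emph{acyclic}.
\end{definition}

Discs are stable under base change, and $C[z]$ is a disc. If $x$ is a unit, a line of the third kind is isomorphic to one of the second kind, with the same centre.

\begin{lemma}[Recognizing discs]\label{recognize}
Let $C'$ be a predisc over $C$.
\begin{enumerate}
\item[(a)] If $\bar C$ is a $C$-algebra which is an absolutely integrally closed domain, with fraction field $\bar F$, then
$R\Gamma_{\et}(\bar C\otimes_CC',\Z/\ell)=R\Gamma_{\et}(\bar F\otimes_CC',\Z/\ell)$.
\item[(b)] If $C$ and $C'$ are henselian along an ideal $I\subset C$, and the geometric fibres over $V(I)$ are acyclic, then $C'$ is a disc.
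\item[(c)] If $C'$ is a disc and $I\subset C$ is any ideal, the $I$-henselization of $C'$ is a disc over that of $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $s,\pi\in\bar C$ with $s^p=x$ and $\pi^p=p$. Map $\Spec\bar C[\tau]$ to a line of the second kind by
\[
 y=s+\pi\tau,\qquad z=\tau^p+\sum_{0<j<p}\tfrac1p\tbinom pj s^{p-j}\pi^j\tau^j .
\]
For the third kind, take $y=s(1+\pi\tau)$ and replace $s$ by $1$ in the formula for $z$. These maps are finite. On geometric fibres they are isomorphisms where $p\ne0$, and are given by $z=\tau^p$ where $p=0$. So they are universal homeomorphisms. For \'etale cohomology we may therefore treat $\bar C\otimes_CC'$ as an ind-smooth $\bar C$-algebra.

The strict henselizations of $\bar C$ are its local rings. Hence $Rj_*\Z/\ell=\Z/\ell$ for the inclusion $j$ of the generic point, and smooth base change gives (a).

For (b), let $\bar F$ be an algebraic closure of a residue field of $C$, and let $\bar C$ be the integral closure of $C$ in $\bar F$. Both $\bar C$ and $\bar C\otimes_CC'$ are $I$-henselian. By Gabber's theorem \cite{Gab}, their torsion \'etale cohomology is that of their quotients by $I$. An ind-smooth affine map with acyclic geometric fibres induces an isomorphism on $\Z/\ell$-cohomology \cite[Expos\'e~XV, \S\S1--2]{SGA4}. Apply this modulo $I$. It follows that $\bar C\otimes_CC'$ has the cohomology of $\bar C$, which is that of a point. Now use (a).

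In (c), the map to the centre extends because a finite algebra over an $I$-henselian ring is $I$-henselian. The fibres over $V(I)$ do not change, so (b) applies.
\end{proof}

\section{Acyclicity over the prime fields}

In this section $k$ is $\Q$ or $\F_p$. We use the stable motivic homotopy category $\SH$, with its six operations and continuity; see \cite[Appendix~C]{Hoy}. A motivic spectrum on which $2$ is invertible splits into a plus part and a minus part, on which $\la-1\ra$ acts by $1$ and $-1$. Call $E$ \emph{negligible} if $E[1/m]^+=0$. A map $D\to D'$ of essentially smooth $k$-algebras is \emph{acyclic} if $E(D)\to E(D')$ is an equivalence for all negligible $E\in\SH(k)$.

\subsection{Stable acyclicity}

\begin{lemma}[An acyclic curve over a field]\label{field}
Let $F$ be a perfect field of finite transcendence degree over $k$. Let $Y=\lim Y_i$ be a cofiltered limit of affine \'etale $\A^1_F$-schemes. Suppose that $Y_{\bar F}$ is acyclic and that $Y$ has a point with values in an extension of degree $1$ or $p$. Then $E(F)\simeq\colim E(Y_i)$ for every negligible $E\in\SH(F)$. More precisely, $\cN\wedge E=0$, where
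\[
 \cN=\colim_i\cofib\bigl(\mathbf 1\to(\Sigma^\infty Y_{i+})^\vee\bigr).
\]
\end{lemma}
\begin{proof}
Smooth curves over $F$ are dualizable. So for any spectrum $G$ and any finitely generated field $K/F$, the spectrum $(\cN\wedge G)(K)$ is the cofibre of $G(K)\to G(Y_K)$. A spectrum is zero if all its Tate twists vanish on these fields. Since the sphere is connective and curves have Nisnevich cohomological dimension one, $\cN$ is bounded below in the homotopy $t$-structure.

\step{1. Motivic cohomology.}
Acyclicity gives $H^a_{\et}(K,\mu_\ell^{\otimes b})=H^a_{\et}(Y_K,\mu_\ell^{\otimes b})$. By the norm residue theorem \cite{Voe}, the complex $\Z/\ell(b)$ is the truncation in degrees at most $b$ of its \'etale counterpart. Hence $K$ and $Y_K$ have the same groups $H^a(-,\Z/\ell(b))$ for $a\le b$. For $a>b+1$ both groups vanish. The group $H^{b+1}(Y_K,\Z/\ell(b))$ consists of the \'etale classes that are Zariski locally zero. Such a class comes from $K$ and vanishes at a point of degree prime to $\ell$, so it is zero.

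Thus $\cN\wedge H\Z/\ell=0$. It follows that $m$ acts invertibly on $\cN\wedge G$ for every $H\Z$-module $G$. In particular $m$ is invertible on $\cN\wedge K^{\mathrm M}_*$, and $\cN\wedge(K^{\mathrm M}_*/2)=0$, where $K^{\mathrm M}_*/2$ is the quotient homotopy module.

\step{2. Powers of the fundamental ideal.}
We claim that $\cN\wedge I^*=0$. Since $I^b/I^{b+1}=K^{\mathrm M}_b/2$ \cite{OVV}, Step~1 shows that the cone of $R\Gamma(K,I^b)\to R\Gamma(Y_K,I^b)$ is independent of $b$. So we may take $b$ larger than the virtual $2$-cohomological dimension of the function fields of all $Y_{i,K}$. The cohomology of $I^b$ is then the integral cohomology of the real spectrum \cite[\S8]{Jac}. In characteristic $p$ it is zero.

In characteristic zero, the real spectrum of $K$ is profinite. Passing to its stalks reduces us to real closed $K$. The curve $Y_{i,K}$ is \'etale over the line, so its real locus is a finite disjoint union of intervals. Hence the real spectrum of $Y_K$ has no higher cohomology. Its locally constant $\Z/2$-valued functions form the group $H^2_{\et}(Y_K,\Z/2)$ \cite[\S7]{Sche}, which equals $H^2_{\et}(K,\Z/2)=\Z/2$. So it is nonempty and connected, proving the claim.

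\step{3. The sphere.}
The zeroth homotopy module of the sphere is $K_*^{\mathrm{MW}}$, an extension of $K_*^{\mathrm M}$ by $I^{*+1}$ \cite{Mor}. By Step~2, $\cN\wedge K_*^{\mathrm{MW}}=\cN\wedge K_*^{\mathrm M}$. Here $m$ is invertible and the minus part is zero. Therefore $\cN/\ell$ and $\cN[1/2]^-$ vanish after smashing with $K_*^{\mathrm{MW}}$. This operation preserves the lowest homotopy module of a bounded-below spectrum, so both spectra are zero. Thus $\cN=\cN[1/m]^+$, and $\cN\wedge E=\cN\wedge E[1/m]^+=0$.
\end{proof}

\begin{proposition}[Discs are acyclic]\label{discacyclic}
Let $D\to D'$ be a map of essentially smooth $k$-algebras. If $D'$ is a disc over $D$, the map is acyclic.
\end{proposition}
\begin{proof}
Let $E$ be negligible. If $k=\Q$, every twisted line is an affine line, and we put $X=\Spec D$. If $k=\F_p$, the twisted line is an affine line over its centre, and we let $X$ be the spectrum of the centre. In the latter case minus parts vanish, so $E[1/m]=0$ and $p$ acts invertibly on $E$. Universal homeomorphisms of $\F_p$-schemes induce equivalences on $\SH[1/p]$ \cite{EK}. Hence $E(X)=E(D)$ in both cases, and below we may replace residue fields by their perfect closures.

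Write $\Spec D'$ as a limit of smooth curves $f_i:Y_i\to X$. It suffices to prove that
\[
 G=\colim_i\cofib(E_X\to f_{i*}f_i^*E_X)
\]
is zero. Otherwise choose $x\in X$ of least codimension such that $G$ is nonzero on $\Spec\mathcal O_{X,x}$. There $G$ is supported on the closed point, with inclusion $\iota$, so $\iota^!G\ne0$. The functor $\iota^!$ commutes with colimits and, since $f_i$ is smooth, with $f_{i*}f_i^*$. Thus $\iota^!G=\cN\wedge\iota^!E_X$, where $\cN$ belongs to the fibre at $x$, and $\iota^!E_X$ is negligible. The centre gives a point of degree $1$ or $p$ on the fibre, because a polynomial $y^p-c$ over a field is irreducible or has a root. This contradicts Lemma~\ref{field}.
\end{proof}

\subsection{Spaces of divisions}

For a ring $C$ put $\cX(C)=|\Um_n(C[\Delta^\bullet])|$. The map $\psi$ is an endomorphism of $\cX$. Given $v\in\Um_n(D)$ and a $D$-algebra $C$, let $L(C)$ be the homotopy fibre of $\psi:\cX(C)\to\cX(C)$ over $v$. We use three known results.

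\begin{enumerate}
\item[(F1)] On smooth affine schemes over $\Z_{(p)}$ or a field, $\cX$ satisfies Nisnevich excision and agrees with the motivic localization of $\A^n\setminus0$ \cite[\S4.2]{AHW}. We write $\cX$ for this motivic space too.
\item[(F2)] If $D$ is essentially smooth over $\Z_{(p)}$ or $k$, every $h\in\Um_n(D[t])$ has the form $h(0)\sigma$, with $\sigma\in E_n(D[t])$ and $\sigma(0)=1$. Indeed $P_h$ is extended by Lindel--Popescu, which gives such a $\sigma$ in $\GL_n(D[t])$, and $\GL_n(D[t])=\GL_n(D)E_n(D[t])$ by \cite[Theorem~1.5]{Sta}.
\item[(F3)] Over a perfect field, a simply connected motivic space which is weakly $S^{4,2}$-cellular is the limit of a tower of connected nilpotent spaces $\cY_i$ with $\cY_0=*$ and fibre sequences
\[
 \cY_{i+1}\longrightarrow\cY_i\longrightarrow\Omega^\infty E_i .
\]
Here the $E_i$ are $\mathbb P^1$-spectra, the spaces $\Omega^\infty E_i$ are connected, and their connectivity tends to infinity. This applies to $\A^n\setminus0$ for $n\ge3$. See \cite[\S4.1, Amplification~4.1.12]{ABH}, and \cite[\S2]{Mat} for this formulation.
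\end{enumerate}
By (F2), a row $v$ over an essentially smooth ring $D$ is divisible exactly when $L(D)\ne\emptyset$.

\begin{proposition}[Invariance of the space of divisions]\label{cartesian}
If $D\to D'$ is an acyclic map of essentially smooth $k$-algebras, then $L(D)\simeq L(D')$ for every $v\in\Um_n(D)$. Equivalently, the square formed by $\psi$ and $\cX(D)\to\cX(D')$ is homotopy cartesian.
\end{proposition}
\begin{proof}
A nilpotent motivic space $\cY$ has a localization $\cY[1/m]$. This construction localizes homotopy sheaves and preserves the fibre sequences in (F3) \cite[\S4.3]{AFH}. Let $k'=k[i]/(i^2+1)$, with its action of $C_2$, and define
\[
 \cY^\natural(X)=\cY[1/m](X_{k'})^{hC_2}.
\]
For a connected space $\Omega^\infty E$ this gives $\Omega^\infty(E[1/m]^+)$. Indeed the minus part vanishes over $k'$, and on the plus part the transfer gives descent for $k'/k$.

Call $\cY$ good if
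\[
 \cY(D)\simeq\cY(D')\times_{\cY^\natural(D')}\cY^\natural(D).
\]
Each $\Omega^\infty E_i$ is good, since the fibre of $E_i\to E_i[1/m]^+$ is negligible. By induction each $\cY_i$ in the tower for $\cX$ is good. On smooth schemes of bounded dimension, the connectivity of $\cX(X)\to\cY_i(X)$ tends uniformly to infinity. The same holds after applying $\natural$, since $C_2$ has no higher cohomology with coefficients in $\Z[1/2]$-modules. The rings $D$ and $D'$ are colimits of smooth algebras of bounded dimension, so $\cX$ is good.

It remains to see that $\psi^\natural$ is an equivalence, for then pasting of cartesian squares proves the proposition. The space $\cX$ is a motivic sphere, and $\psi$ has degree $(m/2)(1+\la-1\ra)$ in the Grothendieck--Witt ring \cite{Mor}. Over $k'$ it is therefore $m$ times the identity. So over $k'$ it is an isomorphism on homology with $\Z[1/m]$-coefficients, and hence an equivalence on the simply connected space $\cX[1/m]$.
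\end{proof}

\section{The descent theorem}

\subsection{Gluing the two characteristics}

In this subsection the superscript $h$ denotes henselization along $p$.

\begin{lemma}[Specialization]\label{special}
Let $D$ be $p$-henselian and essentially smooth over $\Z_{(p)}$, and let $v\in\Um_n(D)$. Then $\pi_0L(D)\to\pi_0L(D/p)$ is surjective, and $\pi_0L(D)\to\pi_0L(D[1/p])$ factors through it.
\end{lemma}
\begin{proof}
\step{1. Surjectivity.}
A component of $L(D/p)$ is represented by a row $\bar u$ and a chain of polynomial homotopies between $v$ and $\psi(\bar u)$. By (F2) these homotopies are given by elementary matrices. The chain therefore lifts to $D$, starting from $v$. It ends at a row $w$ which reduces to $\psi(\bar u)$. By Hensel's lemma in $D/(w_2,\dots,w_n)$, there is a lift $u_1\in D$ of $\bar u_1$ with $w_1-u_1^m\in(w_2,\dots,w_n)$. The linear homotopy from $w$ to $\psi(u_1,w_2,\dots,w_n)$ is unimodular and is constant modulo $p$. Adding it to the chain gives the required lift.

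\step{2. Factorization.}
Put $D_s=D[\Delta^s]^h$. The map $D_\bullet\to(D/p)[\Delta^\bullet]$ is surjective. Its kernel is a module over the contractible simplicial ring $\Z[\Delta^\bullet]$, so it is a trivial Kan fibration. Unimodularity over $D_s$ is detected modulo $p$. Hence $|\Um_n(D_\bullet)|\simeq\cX(D/p)$. We obtain a square, compatible with $\psi$ and $v$,
\[
 \begin{array}{ccc}
 \cX(D)&\longrightarrow&|\Um_n(D_\bullet)|\simeq\cX(D/p)\\
 \downarrow&&\downarrow\\
 \cX(D[1/p])&\longrightarrow&|\cX(D_\bullet[1/p])| .
 \end{array}
\]
It commutes up to natural homotopy. Indeed both routes factor through $|\Um_n(D[\Delta^\bullet\times\Delta^\bullet])|$, and the two maps from $\cX(D)$ to this space are sections of the equivalence given by restriction to the diagonal.

By Lemma~\ref{recognize}(c), $D_s$ is obtained from $D$ by $s$ successive discs. Thus $D[1/p]\to D_s[1/p]$ is acyclic, and so are all structure maps of $D_\bullet[1/p]$. By Proposition~\ref{cartesian}, $\psi$ is a cartesian transformation of the simplicial space $\cX(D_\bullet[1/p])$. The fibres of the realization of a cartesian transformation are its fibres in degree zero. So the bottom arrow is an equivalence on the fibres of $\psi$ over $v$, and the square gives the factorization.
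\end{proof}

\begin{proposition}[Descent for smooth rings]\label{smoothdescent}
Let $D\to D'$ be a map of essentially smooth $\Z_{(p)}$-algebras such that
\begin{equation}\label{three}
 D/p\to D'/p,\qquad D[1/p]\to D'[1/p],\qquad D^h[1/p]\to D'^h[1/p]
\end{equation}
are acyclic. A row $v\in\Um_n(D)$ which is divisible over $D'$ is divisible.
\end{proposition}
\begin{proof}
Choose $\delta\in\pi_0L(D')$. By Proposition~\ref{cartesian}, its restrictions to $D'/p$ and $D'[1/p]$ come from classes $\bar\alpha\in\pi_0L(D/p)$ and $\beta\in\pi_0L(D[1/p])$. Lift $\bar\alpha$ to $\alpha\in\pi_0L(D^h)$ by Lemma~\ref{special}. The classes $\alpha$ and $\delta$ agree over $D'/p$. By the same lemma for $D'^h$, they agree over $D'^h[1/p]$. So $\alpha$ and $\beta$ agree over $D'^h[1/p]$, and hence over $D^h[1/p]$. By (F1),
\[
 L(D)\simeq L(D^h)\times_{L(D^h[1/p])}L(D[1/p]),
\]
and we have shown that this space is nonempty.
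\end{proof}

\subsection{Singular rings and Suslin's question}

\begin{theorem}[Descent of divisibility]\label{descent}
Let $C$ be admissible, and let $C'$ be a Noetherian disc over $C$ on a line of the first or second kind.
\begin{enumerate}
\item[(a)] A row in $\Um_n(C)$ which is divisible over $C'$ is divisible.
\item[(b)] If the line is $C[z]$, a row in $\Um_n(C')$ is divisible whenever its image over the centre $C$ is divisible.
\end{enumerate}
\end{theorem}
\begin{proof}
\step{1. Smooth lifts.}
Write $C$ as an ind-\'etale algebra over $D_0/J$, where $D_0$ is a polynomial ring over $\Z_{(p)}$ in finitely many variables. For a line of the second kind, arrange that $x$ is the image of one of the variables. There is a unique $J$-henselian ind-\'etale $D_0$-algebra $D$ with $D/J=C$ \cite[\S2.2]{BS}.

The ring $D$ is Noetherian. Indeed its $J$-adic completion is Noetherian, and is flat over $D_0$ by the local criterion. The completion is therefore flat over the ind-\'etale algebra $D$, and faithfully so because $J$ lies in the Jacobson radical.

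The twisted line lifts to a twisted line over $D_0$, which is again a polynomial ring over $\Z_{(p)}$. The same construction then lifts $C'$ to a $J$-henselian essentially smooth ring $D'$. By the henselian property, the map $C\to C'$ and the map to the centre lift. Thus $D'$ is a predisc over $D$, and it is a disc by Lemma~\ref{recognize}(b).

\step{2. Descent.}
By base change and Lemma~\ref{recognize}(c), the three maps \eqref{three} are discs. They are acyclic by Proposition~\ref{discacyclic}. Unimodular rows lift from $C$ to $D$ and from $C'$ to $D'$, and by Lemma~\ref{hensel} this does not affect divisibility. Proposition~\ref{smoothdescent} now gives (a). In case (b) the centre gives a retraction $D'\to D$. Its three associated maps are left inverses of acyclic maps, so they are acyclic. Apply Proposition~\ref{smoothdescent} to this retraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{suslin}]
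Rows of length at most two are completable, so let $n\ge3$ and $m=(n-1)!$. Let $p$ be the residue characteristic of $C$ if it is positive, and any prime at least $n$ otherwise. Then $C$ is a $\Z_{(p)}$-algebra and $p\nmid m$.

Over any $\Z_{(p)}$-algebra $C_1$, a row $v\in\Um_n(C_1[t])$ is divisible if $v(0)$ is. To see this, descend the data to a finitely generated subalgebra and apply Theorem~\ref{descent}(b). A unimodular row over $C$ has a unit entry. By induction on $s$, all rows in $\Um_n(C[t_1,\dots,t_s])$ are divisible, and \eqref{factorial} completes them.

Projective $R[t_1,\dots,t_s]$-modules are stably free because $R$ is regular local. Unimodular rows of length at least $d+2$ over this ring are completable by Suslin's stability theorem \cite[Chapter~III, \S3]{Lam}. Shorter rows are covered by the first assertion. Hence all stably free modules are free.
\end{proof}

\part{Tilting and the parameter divisor}

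\section{Homotopies over the unit disc}

\subsection{Points and close rows}

Let $C$ be a ring with a chosen element $r$. A \emph{point} of $C$ is a multiplicative ultrametric seminorm, bounded by $1$, with $0<|r|<1$. It defines a map to a complete valuation ring of rank one. Thus $C$, its $r$-henselization and its $r$-adic completion have the same points. For a row $v$ over $C[1/r]$ we put $|v|=\max|v_i|$.

If $r$ lies in the Jacobson radical, then
\begin{equation}\label{null}
 \text{an ideal of $C$ which vanishes at no point contains a power of $r$.}
\end{equation}
Indeed, let $\mathfrak p$ be a prime not containing $r$. Then $C/\mathfrak p$ lies in a valuation ring in which $r$ is not a unit. A suitable localization and quotient of that ring has rank one and gives a point vanishing on $\mathfrak p$.

A \emph{disc homotopy} is a row $V\in C[1/r][t]^n$ which vanishes at no point of $C[t]$. We write $\sim$ for the equivalence relation generated by $V(0)\sim V(1)$. Two rows $v,w$ are \emph{close} if $|v-w|<|v|$ at every point. In that case $v+t(w-v)$ is a disc homotopy. A unimodular row satisfies $|v|\ge|r|^N$ at all points for some $N$, so it is close to every sufficiently good $r$-adic approximation.

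\begin{proposition}[Invariance under disc homotopy]\label{homotopy}
If $C$ is $r$-henselian and $v\sim w$ in $\Um_n(C[1/r])$, then $v$ is divisible if and only if $w$ is.
\end{proposition}
\begin{proof}
Let $V$ be a disc homotopy with $V(0)$ divisible, and let $C'$ be the $r$-henselization of $C[t]$. By \eqref{null}, $V$ is unimodular over $C'[1/r]$. These data descend to the $r$-henselization of a finitely generated subalgebra, so we may assume that $C$ is admissible. By Lemma~\ref{recognize}(c), $C'[1/r]$ is a disc over $C[1/r]$. Theorem~\ref{descent}(b) shows that $V$ is divisible, and hence so is $V(1)$. For the converse replace $t$ by $1-t$.
\end{proof}

\begin{corollary}[Completions]\label{complete}
Let $C$ be $r$-henselian, with $r$-adic completion $\widehat C$.
\begin{enumerate}
\item[(a)] A row $v\in\Um_n(C[1/r])$ which is divisible over $\widehat C[1/r]$ is divisible.
\item[(b)] If $C=\widehat C$ and $V\in\Um_n(C\la t\ra[1/r])$ has $V(0)$ divisible, then $V$ is divisible.
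\end{enumerate}
\end{corollary}
\begin{proof}
For (a), write $vg=\psi(u)$ over $\widehat C[1/r]$. Approximate $u$ and the elementary factors of $g$ over $C[1/r]$. This gives $u'$ and $g'\in E_n(C[1/r])$ such that $vg'$ is close to $\psi(u')$.

For (b), we may replace $V$ by a close row which is polynomial in $t$. Then $V(st)$ is a disc homotopy over $C\la t\ra$, with parameter $s$, from $V(0)$ to $V$.
\end{proof}

\subsection{The contraction lemma}

The next lemma is a variant of the Horrocks--Quillen method of extending over infinity. It will be applied to a row in characteristic $p$, and then to a matrix in mixed characteristic. Points are taken with respect to the variable $T$.

\begin{lemma}[Contraction]\label{contract}
Let $S$ be a local ring, let $w$ be an $i\times\nu$ matrix over $S[T]$ with $i<\nu$, and let $N\ge1$. There is an $i\times\nu$ matrix $V=V(t)$ over $S[T,t]$ with the following properties.
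\begin{enumerate}
\item[(a)] $V(1)\equiv w\pmod{T^N}$.
\item[(b)] $V(0)=\operatorname{diag}(T^{M_1},\dots,T^{M_i})\,c$, where $c$ is a matrix over $S$ with an invertible maximal minor.
\item[(c)] Let $j\le i$, and let $\varphi$ be a nonunit of $S$. If the first $j$ rows of $V(1)$ are independent at all points of $S[T]$ with $|\varphi|\le|T|$, then the first $j$ rows of $V$ are independent at all points of $S[T,t]$ with $|\varphi|\le|T|$.
\end{enumerate}
\end{lemma}
\begin{proof}
\step{1. General position over the residue field.}
Let $\kappa$ be the residue field. We construct rows $w'_a\equiv w_a\pmod{T^N}$, of degree at most $M_a$, whose reductions are independent on $\mathbb P^1_\kappa\setminus0$ when regarded as sections of $\mathcal O(M_a)^\nu$.

Suppose that the rows before $w'_a$ have been chosen. The quotient of $\mathcal O^\nu$ by the saturation of their span is a bundle $\mathcal Q=\bigoplus\mathcal O(e_\mu)$ of rank at least two. A section of $\mathcal Q(M)$ is a tuple of polynomials $q_\mu$ of degrees at most $e_\mu+M$. Choose such a tuple congruent to the image of $w_a$ modulo $T^N$, as follows. First fix $q_2\ne0$. For large $M$, the Chinese remainder theorem then gives $q_1$ of degree exactly $e_1+M$ which vanishes at no nonzero root of $q_2$. The tuple has no zero outside $T=0$. For large $M$, sections of $\mathcal Q(M)$ divisible by $T^N$ lift to sections of $\mathcal O(M)^\nu$ divisible by $T^N$. So the tuple lifts to a section of $\mathcal O(M)^\nu$ congruent to $w_a$. Lift its coefficients of degree at least $N$ to $S$, keep the lower coefficients of $w_a$, and put $M_a=M$.

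\step{2. The homotopy.}
Let the rows of $V$ be $t^{M_a}w'_a(T/t)$. Then (a) holds, and (b) expresses independence at infinity.

For (c), let $Z$ be the quotient of $S[T]$ by the maximal minors of the first $j$ rows of $w'=V(1)$. One of these minors has invertible leading coefficient, so $Z$ is finite over $S$. Its closed fibre is supported at $T=0$, so $T$ lies in its Jacobson radical. By hypothesis $Z/\varphi$ has no points. Thus $T^b\in\varphi Z$ for some $b\ge1$, by \eqref{null}.

Suppose that the first $j$ rows of $V$ are dependent at a point with $|\varphi|\le|T|$, with values in a field $K$. By (b), $t\ne0$ in $K$. Then $T\mapsto T/t$ defines a map $Z\to K$, which lands in the valuation ring because $Z$ is finite over $S$. We obtain
\[
 |T/t|^b\le|\varphi|\le|T|<1,\qquad |T|\le|T/t|.
\]
So this map is a point of $S[T]$ in the given region at which the rows of $V(1)$ are dependent. This contradicts the hypothesis.
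\end{proof}

\section{Divisibility away from the parameter divisor}\label{tilting}

In this section $R$ is a regular local ring of mixed characteristic $(0,p)$, essentially of finite type over $\Z$, and $r$ is a regular parameter. Its dimension $d$ is arbitrary. Fix $e\ge1$. For an $R$-algebra $R'$, let
\[
 U(R')=\text{the $r$-henselization of }R'[u]/(ru-p^e).
\]

\begin{theorem}[Divisibility outside the tube]\label{outer}
Every row in $\Um_n(R[1/r])$ is divisible over $U(R)[1/r]$.
\end{theorem}

\subsection{A tower of discs}

\begin{lemma}[A hypersurface presentation]\label{present}
We can write $R=\fS/(\xi)$, where $\fS$ is a local ring of an \'etale $\Z_{(p)}[x_1,\dots,x_{d'}]$-algebra, the elements $x_1,\dots,x_d$ map to a regular system of parameters, $x_1$ maps to $r$, and $\xi\in p+(x_1,\dots,x_d)$.
\end{lemma}
\begin{proof}
Complete $r$ to a regular system of parameters, and adjoin lifts of a separating transcendence basis of the residue field over $\F_p$. The resulting map $\Z_{(p)}[x]\to R$ is unramified at the closed point. Hence $R$ is a quotient of a local ring $\fS$ of an \'etale algebra. This ring is regular of dimension $d+1$, with maximal ideal $(p,x_1,\dots,x_d)$. The kernel is a prime of height one and contains an element $\xi\in p+(x_1,\dots,x_d)$. This element is prime, so it generates the kernel.
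\end{proof}

\begin{lemma}[The tower]\label{tower}
There is a local $R$-algebra $R_\infty$, henselian along $(p,r)$, with the following properties.
\begin{enumerate}
\item[(a)] Each $x\in R_\infty$ has the form $y^p-pz$, with $z$ in the maximal ideal.
\item[(b)] There are elements $r_0=r,r_1,r_2,\dots$ with $r_{j+1}^p\in r_j(1+pR_\infty)$.
\item[(c)] A row in $\Um_n(U(R)[1/r])$ which is divisible over $U(R_\infty)[1/r]$ is divisible.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R_0$ be the $r$-henselization of $R$. Given $R_j$, let $R_{j+1}$ be the henselization along $(p,z)$ of
\[
 R_j[y,z]/(y^p-x-pz)\qquad\text{or}\qquad R_j[y,z]/(y^p-x-pxz),
\]
where $x\in R_j$, and $x$ divides $r$ in the second case. The quotient by $(p,z)$ is $(R_j/p)[y]/(y^p-x)$, which is local and $r$-henselian. So $R_{j+1}$ is local and henselian along $(p,z,r)$. All these rings are countable. We can therefore order the steps so that $R_\infty=\colim R_j$ satisfies (a) and (b).

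The ring $U(R_{j+1})$ is ind-\'etale over a twisted line over $U(R_j)$. The condition in Definition~\ref{discdef} holds because $r$ divides $p^e$ in $U(R_j)$. The centre is $r$-henselian, hence $p$-henselian, so it receives a map from $U(R_{j+1})$. Thus we have a predisc.

Its geometric fibres over $V(r)$ are obtained by field extension from those of the predisc $R_j/p\to R_{j+1}/p$. Let $\bar C$ be an absolutely integrally closed domain, integral over $R_j/p$. Then $\bar C\otimes_{R_j}R_{j+1}$ is $z$-henselian, and its quotient by $z$ is a nilpotent thickening of $\bar C$. By Gabber's theorem it has the cohomology of a point. By Lemma~\ref{recognize}(a) the fibres over $V(r)$ are acyclic, and by Lemma~\ref{recognize}(b) we have a disc.

After inverting $r$, each line is of the second kind. A row which is divisible over $U(R_\infty)[1/r]=\colim U(R_j)[1/r]$ is divisible at a finite stage. Repeated use of Theorem~\ref{descent}(a) proves (c).
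\end{proof}

\subsection{Teichm\"uller approximation}

Let $\widehat R_\infty$ be the $p$-adic completion, and let $R^\flat=\lim_{x\mapsto x^p}R_\infty/p$. This is a perfect local ring; let $\kappa$ be its residue field. Let $B$ be the perfect closure of the $T$-henselization of $R^\flat[T]$. Points of $B$ are taken with respect to $T$.

\begin{lemma}[A Witt vector model]\label{model}
The map $\fS\to\widehat R_\infty$ factors as
\[
 \fS\xrightarrow{\ \lambda\ }W(B)\xrightarrow{\ \theta\ }\widehat R_\infty,
\]
where $\lambda(x_1)\in[T]W(B)^\times$ and $\lambda(\xi)\in[f]+pW(B)^\times$. Here $f\in f_0+TB$ for a nonunit $f_0\in R^\flat$.
\end{lemma}
\begin{proof}
Frobenius is surjective on $R_\infty/p$, so Fontaine's map $\theta:W(R^\flat)\to\widehat R_\infty$ is surjective. The sequence $(r_j)$ defines $\rho\in R^\flat$ with $\theta[\rho]=\lim r_j^{p^j}\in r(1+p\widehat R_\infty)$. Choose $\epsilon\in1+pW(R^\flat)$ with $\theta([\rho]\epsilon)=r$.

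For $i\ge2$, lift the image of $x_i$ to $X_i\in W(R^\flat)$. We may arrange that $X_2,\dots,X_d$ map to zero in $W(\kappa)$. Indeed they map into $pW(\kappa)$. By Lemma~\ref{tower}(a) we have $p(1+z)=y^p$ for some nonunits $y,z$. For lifts $Y,Z$, the element $p(1+Z)-Y^p$ lies in $\ker\theta$ and maps to a generator of $pW(\kappa)$. Subtract suitable multiples of it.

Let $\bar R$ be the reduced quotient of $R_\infty/(p,r)$. The surjection $R^\flat\to R_\infty/p$ is a limit of surjections with locally nilpotent kernels. Hence $R^\flat\to\bar R$ has henselian kernel. In particular $T\mapsto\rho$ defines a map $B\to R^\flat$, through which we extend $\theta$ to $W(B)$. The surjections from $W(B)$ and $\widehat R_\infty$ to $\bar R$ also have henselian kernels. Since $\fS$ is ind-\'etale over $\Z_{(p)}[x]$, the map $\fS\to\bar R$ has a unique lift $\lambda$ with
\[
 \lambda(x_1)=[T]\epsilon,\qquad\lambda(x_i)=X_i\quad(i\ge2).
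\]
By uniqueness of lifts to $\widehat R_\infty$, the composite $\theta\lambda$ is the given map.

The ring $B$ is local with residue field $\kappa$, and $\lambda(x_1),\dots,\lambda(x_d)$ vanish in $W(\kappa)$. So $\lambda(\xi)$ maps to $p$ there. Thus $\lambda(\xi)\in[f]+pW(B)^\times$ for a nonunit $f$. By uniqueness again, $\lambda$ modulo $p$ factors through the $T$-henselization of $R^\flat[T]$. This gives $f\in f_0+TB$.
\end{proof}

We recall some standard facts; see \cite[\S\S4--5]{Ked} and \cite[\S3]{KL}. A multiplicative ultrametric seminorm bounded by $1$ on a perfect ring extends to its Witt vectors by $\|\sum p^j[c_j]\|=\sup|c_j|$. Suppose that $\theta$ maps the Witt vectors to a $p$-complete ring $C$, and put $c^\sharp=\theta[c]$. A seminorm of this kind on $C$, with $|p|<1$, induces one on the perfect ring by $|c|=|c^\sharp|$. It satisfies $|\theta(b)|\le\|b\|$, and consequently
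\begin{equation}\label{sharp}
 |c^\sharp-c'^\sharp|\le\max\bigl(|c-c'|,\ |p||c|,\ |p||c'|\bigr).
\end{equation}

\begin{lemma}[Approximation of a row]\label{approx}
Let $a\in\fS^n$, and suppose that the ideal of $R$ generated by its entries contains $r^N$. There are rows $w\in B^n$ and $b\in W(B)^n$ with
\[
 \lambda(a)\equiv[w]+pb\pmod{\lambda(\xi)},
\]
such that $|w|\ge|T|^N$ and $\|b\|\le|w|$ at all points of $B$ with $|f|^e\le|T|$.
\end{lemma}
\begin{proof}
We use Kedlaya's iteration \cite[\S5]{Ked}. Choose a unit $\varepsilon$ with $p\equiv[f]\varepsilon$ modulo $\lambda(\xi)$. Starting from $\alpha_0=\lambda(a)$, write $\alpha_j=[w_j]+pb_j$ and put $\alpha_{j+1}=[w_j]+[f]\varepsilon b_j$. These rows are all congruent modulo $\lambda(\xi)$. At a point with $|f|<1$ we claim that
\[
 \|\alpha_j\|\le\max(|w_j|,|f|^j).
\]
This is clear for $j=0$; assume it for $j$. If $|w_j|>|f|\|\alpha_j\|$, then $|w_{j+1}|=|w_j|\ge\|\alpha_{j+1}\|$. Otherwise the inductive bound forces $\|\alpha_j\|\le|f|^j$, and $\|\alpha_{j+1}\|\le|f|\|\alpha_j\|\le|f|^{j+1}$.

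Take $w=w_{eN}$ and $b=b_{eN}$. At a point with $|f|^e\le|T|$ we have $\|b\|\le\max(|w|,|T|^N)$. Let $K$ be the completed residue field of the point. The ring $W(\mathcal O_K)/\lambda(\xi)$ is the valuation ring of an untilt of $K$, or is $\mathcal O_K$ if $f$ vanishes in $K$. In it $|[c]|=|c|$ and $|p|=|f|<1$. It is an algebra over $R=\fS/(\xi)$, with $|r|=|T|$. Hence $|a|\ge|T|^N$ there. If $|w|<|T|^N$, the formula $a=[w]+pb$ would give $|a|<|T|^N$. So $|w|\ge|T|^N$, and both bounds follow.
\end{proof}

\subsection{Contraction in the tilt}

\begin{proof}[Proof of Theorem~\ref{outer}]
Let $\Omega$ be the $r$-adic completion of $U(R_\infty)$. It is $p$-complete because $r$ divides $p^e$. So $\theta$ maps $W(B)$ to $\Omega$. Each point of $\Omega$ induces a point of $B$, with $|T|=|r|$ and $|f|=|p|$. This point lies in the region $|f|^e\le|T|$.

Let $v\in\Um_n(R[1/r])$, and write $v=r^{-h}a$ with $a\in R^n$. Apply Lemma~\ref{approx} to a lift of $a$. At every point of $\Omega$ we have $|a-w^\sharp|\le|p||w^\sharp|<|w^\sharp|$. Thus $a\sim w^\sharp$ over $\Omega$.

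\step{1. The homotopy in characteristic $p$.}
Choose a power $q$ of $p$ such that $w$ is defined over the henselization of $R^\flat[T^{1/q}]$. This polynomial ring has the same points as $B$. Since $f^e\equiv f_0^e\pmod T$, our region is defined by $|\varphi|\le|T^{1/q}|$, where $\varphi=f_0^{e/q}$. Choose a polynomial row congruent to $w$ modulo $T^{N+1}$, and apply Lemma~\ref{contract} to it, over $S=R^\flat$ and with variable $T^{1/q}$. We obtain a row $V$ over $R^\flat[T^{1/q},t]$ with $V(1)\equiv w\pmod{T^{N+1}}$.

On the region, $|V(1)-w|<|w|$, so $V(1)$ does not vanish. By Lemma~\ref{contract}(c), $V$ vanishes at no point lying over the region. By \eqref{sharp}, $w^\sharp$ is close to $V(1)^\sharp$. By Lemma~\ref{contract}(b), $V(0)^\sharp$ has an entry which is a unit of $\Omega[1/r]$.

\step{2. Untilting the homotopy.}
Let $\Omega'$ be the $r$-adic completion of $\Omega[t^{1/p^\infty}]$. The map $\theta$ extends to $W(B[t^{1/p^\infty}])\to\Omega'$, sending $[t^{1/p^j}]$ to $t^{1/p^j}$. The row $V^\sharp$ vanishes at no point of $\Omega'$, since $|V^\sharp|=|V|$ at the induced point. By \eqref{null} it is unimodular over $\Omega'[1/r]$. Sending all $t^{1/p^j}$ to $0$, or all to $1$, takes it to $V(0)^\sharp$ or $V(1)^\sharp$.

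Choose a row close to $V^\sharp$ which is polynomial in some $t^{1/p^j}$. It is a disc homotopy in that variable, and its ends are close to $V(0)^\sharp$ and $V(1)^\sharp$. Hence $V(0)^\sharp\sim V(1)^\sharp$.

\step{3. Descent.}
Multiplying all these homotopies by $r^{-h}$ gives $v\sim r^{-h}V(0)^\sharp$. The last row has a unit entry. By Proposition~\ref{homotopy}, $v$ is divisible over $\Omega[1/r]$. By Corollary~\ref{complete}(a) it is divisible over $U(R_\infty)[1/r]$, and Lemma~\ref{tower}(c) finishes the proof.
\end{proof}

\section{Crossing the parameter divisor}

In this section $R$ is the $r$-adic completion of a ring as in Section~\ref{tilting}. Put $S=R/r$, $A=R[1/r]$ and $A\la t\ra=R\la t\ra[1/r]$. Two projective $A$-modules are \emph{disc homotopic} if they are joined by a finite chain of pairs $Q(0),Q(1)$, each obtained by specializing a projective $A\la t\ra$-module $Q$. For $e\ge1$ put
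\[
 R_\out=R\la u\ra/(ru-p^e),\qquad R_\inn=R\la s\ra/(r-p^es),\qquad R_\circ=R_\inn\la u\ra/(us-1).
\]
Let $A_\out$, $A_\inn$ and $A_\circ$ be the results of inverting $r$.

\begin{theorem}[Deformation to a free module]\label{cross}
There is an $e\ge1$ such that every projective $A$-module which is free over $A_\out$ is disc homotopic to a free module.
\end{theorem}

If $r$ divides $p$, then $A_\out=A$ and there is nothing to prove. So we assume that $S$ has characteristic zero.

\begin{lemma}[Splitting of a thin tube]\label{tube}
For a suitable $e$, the ring $R_\inn$ is isomorphic to the $ps$-adic completion of $S[s]$, by a map which preserves $s$.
\end{lemma}
\begin{proof}
We use Newton's method. By Lemma~\ref{present}, $S=\fS_0/(\xi_0)$, where $\fS_0=\fS/x_1$ is ind-\'etale over $\Z_{(p)}[x_2,\dots,x_{d'}]$. The ring $S[1/p]$ is regular, hence essentially smooth over $\Q$. By the Jacobian criterion, $p^b=\sum c_i\partial_i\xi_0$ in $S$ for some $b$ and some $c_i\in R$. Put $e=2b+1$. The ring $R_\inn$ is $ps$-adically complete, and $R_\inn/ps=S[s]/ps$.

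Lift $\fS_0\to S$ to $\fS_0\to R$, sending each $x_i$ to its image in $R$. Then $\xi_0$ maps into $rR$. In $R_\inn$ we therefore have
\[
 \xi_0=p^{2b}\cdot ps\,\gamma,\qquad \sum c_i\partial_i\xi_0=p^b\eta,
\]
with $\gamma\in R_\inn$ and $\eta$ a unit. The substitution $x_i\mapsto x_i+p^bc_iZ$ extends by \'etaleness to a map $\fS_0\to R_\inn[[Z]]$. By Taylor expansion it sends $\xi_0$ to
\[
 p^{2b}\bigl(ps\,\gamma+\eta Z+Z^2G(Z)\bigr)
\]
for some power series $G$. The expression in parentheses has a zero $Z\in psR_\inn$. Evaluating there gives a map $S\to R_\inn$ which lifts the canonical map to $S[s]/ps$.

The induced map from the completion of $S[s]$ is an isomorphism modulo $ps$. Since $r,p^e$ is a regular sequence, $R_\inn$ is a completion of the domain $R[r/p^e]$, and $ps$ is a nonzerodivisor in it. Completeness now shows that the map is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cross}]
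Choose $e$ as in Lemma~\ref{tube}. Put $R'=S[[r]]$, and form $A'$, $A'_\out$, $A'_\inn$ and $A'_\circ$ from $R'$ as above.

\step{1. Transfer to the split ring.}
The rings $A_\out$ and $A_\inn$ form a Laurent cover of the Tate ring $A$, with overlap $A_\circ$. Since $R$ is Noetherian, $A$ is sheafy, and projective modules glue along this cover \cite[Theorem~2.7.7]{KL}. By a \emph{pair} over $A$ we mean a projective $A$-module with a basis over $A_\out$. Thus pairs are equivalent to projective $A_\inn$-modules with a basis over $A_\circ$.

Lemma~\ref{tube} identifies $A_\inn\to A_\circ$ with $A'_\inn\to A'_\circ$. So pairs over $A$ are equivalent to pairs over $A'$. The same holds over $A\la t\ra$ and $A'\la t\ra$, compatibly with specialization at $0$ and $1$.

\step{2. Pairs as matrices.}
Let $P$ be free over $A_\out$, of rank $g$. The ring $A$ is factorial, so rank-one projectives are free and we may assume $g\ge2$. Choose a basis over $A_\out$, and let $P'$ be the module of the corresponding pair over $A'$. Since $R'$ is regular local, $K_0(A')=\Z$ and $P'$ is stably free. Write $P'$ as the quotient of $A'^{\,\nu}$ by $j=\nu-g$ rows whose maximal minors generate the unit ideal. Lifting the basis completes these rows to a matrix $\Sigma\in\GL_\nu(A'_\out)$.

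Call a $(\nu-1)\times\nu$ matrix over $A'_\out\la t\ra$ \emph{allowed} if its maximal minors generate the unit ideal, and its first $j$ rows are given over $A'\la t\ra$, with maximal minors generating the unit ideal there. An allowed matrix can be completed by a last row to an invertible matrix over $A'_\out\la t\ra$. The completion defines a pair over $A'\la t\ra$: divide by the first $j$ rows and use the others as basis. We may prescribe the completion at $t=1$, by multiplying on the left by a constant invertible matrix which changes only the last row.

\step{3. Contraction of the pair.}
Let $w$ consist of the first $\nu-1$ rows of $\Sigma$. The ring $S[r^{\pm1}]$ is dense in both $A'$ and $A'_\out$. Approximate the first $j$ rows of $w$ in $A'$, and the others in $A'_\out$, by Laurent polynomials. Then multiply everything by a power of $r$ to clear denominators; this does not change $P$. We obtain a matrix $w_0$ over $S[r]$ and an integer $N$ with the following property: for every polynomial matrix $w'\equiv w_0\pmod{r^N}$, the matrix $w'+t(w-w')$ is allowed. Indeed, generating the unit ideal is stable under small perturbations.

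Apply Lemma~\ref{contract} to $w_0$, with $T=r$. Part (c), used with $\varphi=0$ for the first $j$ rows and with $\varphi=p^e$ for all rows, together with \eqref{null}, shows that $V$ is allowed. The two allowed matrices $V(1)+t(w-V(1))$ and $V$ join our pair to a pair defined by a completion of $V(0)$.

By part (b), all rows of $V(0)$ are defined over $A'$, and they have an invertible maximal minor. So in the final pair, the first $g-1$ basis vectors extend over $A'_\inn$ to a basis of a direct summand. The corresponding $A$-module therefore has a free direct summand of rank $g-1$. The complement has rank one, so this module is free. By Step~1 it is disc homotopic to $P$.
\end{proof}

\part{Projective modules}

\section{Freeness in every rank}

Now let $R$, $r$ and $d\le p$ be as in Theorem~\ref{main}. If $d\le2$, then $A$ is a principal ideal domain and its projective modules are free. So assume $d\ge3$. Then $p$ is odd, and $m=(d-1)!$ is even and prime to $p$.

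To prove freeness we may replace $R$ by its $r$-adic completion $\widehat R$. Indeed, a projective $A$-module which is free over $\widehat R[1/r]$ extends to a projective $R$-module by formal gluing \cite{BL}, and is therefore free. We assume that $R$ is $r$-adically complete, and again write $S=R/r$ and $A\la t\ra=R\la t\ra[1/r]$.

\subsection{Families over the unit disc}

\begin{lemma}[Long rows]\label{long}
Unimodular rows of length $n\ge d+1$ over $A\la t\ra$, and hence over $A$, are completable.
\end{lemma}
\begin{proof}
Put $\Lambda=R\la t\ra$, and let $v$ be such a row. By prime avoidance, elementary operations arrange that $(v_2,\dots,v_n)$ has height at least $d$. Let $I$ be its contraction to $\Lambda$. Every prime containing $I+(r)$ has height at least $d+1$. It corresponds to a prime of height $d$ in $\Lambda/r=S[t]$, so to a closed point over the closed point of $S$. Hence $\Lambda/(I,r)$ is finite over $R$. By completeness so is $\Lambda/I$. Thus $I$ contains a monic polynomial $g\in R[t]$.

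For every monic $h\in R[t]$ we have $\Lambda/h=R[t]/h$. So $v_1$ is congruent modulo $g$ to a polynomial $b\in A[t]$ of degree less than $\deg g$. Choose $N$ with $r^Nb\in R[t]$, and put $h=g+r^Nb$. Elementary operations replace $v_1$ by $r^{-N}h$, and then replace the other entries by polynomials. The new row is unimodular over $A[t]$, because $A[t]/h=A\la t\ra/h$. Its projective module becomes free after inverting the monic polynomial $h$. By the affine Horrocks theorem of Quillen and Suslin \cite[Theorem~3]{Qui}, that module is free.
\end{proof}

\begin{lemma}[Freeness in families]\label{families}
A projective $A$-module which is disc homotopic to a free module is free.
\end{lemma}
\begin{proof}
By the symmetry $t\mapsto1-t$, it suffices to show that a projective $A\la t\ra$-module $Q$ is free if $Q(0)$ is. The ring $\Lambda=R\la t\ra$ is regular, and $K_0(\Lambda)=K_0(S[t])=\Z$. Hence $K_0(A\la t\ra)=\Z$, and $Q$ is stably free.

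Removing one free summand at a time reduces us to $Q=P_V$ for a unimodular row $V$ of some length $n$. The cases $n\le2$ are trivial, and Lemma~\ref{long} covers $n>d$. Let $3\le n\le d$. Since $Q(0)$ is free, multiplication by a matrix in $\GL_n(A)$ arranges that $V(0)=(1,0,\dots,0)$. Then $V$ is divisible by Corollary~\ref{complete}(b), and is completable by \eqref{factorial}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $K_0(A)=\Z$, projective $A$-modules are stably free. By Lemma~\ref{long}, it suffices to show that $P_v$ is free for $v\in\Um_n(A)$ with $3\le n\le d$.

By a theorem of Popescu \cite{Pop}, every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\Z$. So there is a local map $R_0\to R$ from such a ring, over which $r$ is defined, and a row $v_0\in\Um_n(R_0[1/r])$ which maps to $v$. The element $r$ is a regular parameter of $R_0$, because its image is one in $R$. The dimension of $R_0$ may exceed $d$, but Part~III has no restriction on the dimension.

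Let $\widehat R_0$ be the $r$-adic completion, and choose $e$ for it by Theorem~\ref{cross}. By Theorem~\ref{outer} and \eqref{factorial}, the module $P_{v_0}$ is free over $U(R_0)[1/r]$. The ring $U(R_0)$ maps to $(\widehat R_0)_\out$. Hence, over $\widehat R_0[1/r]$, the module $P_{v_0}$ is disc homotopic to a free module. Base change along $\widehat R_0\to R$ gives the same conclusion for $P_v$. By Lemma~\ref{families}, $P_v$ is free.

For the last assertion, return to the original ring $A$. A unimodular column in the standard symplectic module is the first vector of a hyperbolic pair. The orthogonal complement of the pair is projective, hence free. If it is nonzero, a basis vector of it begins another hyperbolic pair. Continuing in this way gives a symplectic basis which starts with the given column.
\end{proof}

\begin{remark}
The hypothesis $p\ge d$ is used only to make $(d-1)!$ prime to $p$. For instance, suppose that $r$ divides $p$. Then $A_\out=A$, and Lemma~\ref{families} is not needed. The same proof then completes every unimodular row of length at most $p$ over $R[1/r]$, in every dimension. For $p<d$ one would also need divisibility by $p$. The descent theorem does not provide this, since discs are acyclic only with coefficients prime to $p$.
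\end{remark}

\section*{Use of AI tools}
The proofs and the text of this paper were produced by an AI system.

\end{document}
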